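\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{cor*}{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}
\newcommand{\fmod}{\textnormal{mod-}}
\newcommand{\udim}{\underline{\dim}\,}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\al}{\bar\alpha}
\newcommand{\be}{\bar\beta}

\title[Finite generation and decidability over tame algebras]{Finite generation and decidability for finite-dimensional modules over tame algebras}
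\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be any tame algebra over an algebraically closed field. We prove that the tuples of dimensions which finitely many pp-pairs take on finite-dimensional $A$-modules form a finitely generated monoid, and that generators can be computed. It follows that the theory of finite-dimensional $A$-modules is decidable over every recursive algebraically closed field, even when arbitrary Presburger conditions on dimensions are allowed. We also show that this theory is axiomatised by a pigeonhole principle. Finite generation and decidability both fail for every finitely controlled wild algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Baur proved that the theory of vector spaces with four subspaces is decidable \cite{Bau80} and that with five subspaces it is not \cite{Bau75}. Prest conjectured that, for finite-dimensional algebras in general, the boundary between decidable and undecidable theories of modules is the boundary between tame and wild \cite{Pre88}. Undecidability is known for finitely controlled wild algebras \cite{GP16}. Decidability is known for tame hereditary algebras, by work of Geisler and of Prest (see \cite{Gei94}), and for tubular algebras, by work of Gregory \cite{Gre21}.

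Gregory's proof brings out a connection with Presburger arithmetic. Over a tubular algebra the dimension of a pp-pair on an indecomposable module is a piecewise linear function of the dimension vector, apart from exceptional slopes, and the dimension vectors themselves form a Presburger set \cite[Sections 7 and 8]{Gre21}. Both facts come from Ringel's description of the module category. No such description is available for an arbitrary tame algebra.

We show that tameness alone forces Presburger behaviour. Our main result is the following.

\begin{theorem*}
Let $A$ be a tame algebra over an algebraically closed field $k$ and let $\varphi_1/\psi_1,\ldots,\varphi_r/\psi_r$ be pp-pairs. Then
\[\bigl\{\bigl(\dim\varphi_1(M)/\psi_1(M),\ldots,\dim\varphi_r(M)/\psi_r(M)\bigr)\ \big|\ \dim M<\infty\bigr\}\]
is a finitely generated submonoid of $\N^r$. If $k$ is recursive then generators can be computed from $A$ and the pp-pairs.
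\end{theorem*}

The rank of a matrix over $A$ acting on $M$, and the dimension of $\Hom(X,M)$ for fixed $X$, are dimensions of pp-pairs. So the theorem says that, as far as any finite list of such invariants can tell, every module is a direct sum of copies of finitely many fixed ones. There is no restriction on the characteristic of $k$ or on the growth of $A$.

\begin{cor*}
Over a recursive algebraically closed field, the theory of finite-dimensional modules over any tame algebra is decidable. So is the question whether a given Presburger condition on the dimensions of given pp-pairs holds in all finite-dimensional modules.
\end{cor*}

This is the tame half of the analogue of Prest's conjecture for finite-dimensional modules. We also identify the models of this theory. They are the modules in which no pp-sort can be cut into definable subquotients and reassembled with a nonzero piece left over (Theorem \ref{axioms}). Behind this is a Positivstellensatz: every valid linear inequality between dimensions of pp-pairs says, up to a positive multiple, that a single pp-pair has non-negative dimension (Corollary \ref{positiv}).

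The theory of finite-dimensional modules is in general different from the theory of all modules, and we make no claim about the latter. We prove that the theorem and the corollary fail for finitely controlled wild algebras (Proposition \ref{wild}), but we do not treat arbitrary wild algebras.

Our method is to resolve all modules, in one step, by summands of a single module which contains the data of the pp-pairs. Iyama \cite{Iya03} showed that resolutions of some finite length exist over any algebra. The closest earlier result is the recent theorem of Chen, Chen, Wen and Xia \cite{CCWX} that tame algebras have representation dimension at most three, which extends \cite{EHIS}. It gives resolutions of length one by some module, constructed from the quotients of sums of copies of the radical. We need that module to have a prescribed summand, and Sections \ref{repeated}--\ref{syzygies} obtain this by a different argument. We share with \cite{CCWX} the idea of using tameness to bound spaces of extensions. In Section \ref{presburger} the resolutions turn the problem into one about lattice points of a polyhedral cone, of the kind that occurs in the theory of general presentations \cite{Fei23}. Free skew fields and Crawley-Boevey's work on generic modules show that every lattice point is attained. Section \ref{decidability} contains the logical consequences.

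\section{Background}\label{background}

Throughout, $k$ is algebraically closed and $A$ is a finite-dimensional $k$-algebra. Modules are right modules. They are finite-dimensional unless they are called arbitrary, pure-injective, endofinite or generic. We write $D=\Hom_k(-,k)$, $(X,Y)=\Hom_A(X,Y)$ and $[X,Y]=\dim(X,Y)$. The quotient of $(X,Y)$ by the maps which factor through $\add N$ is denoted $(X,Y)_N$.

\subsection{pp-pairs and coherent functors}
A functor $\Phi$ on arbitrary modules is \textbf{coherent} if it is the cokernel of $(f,-)$ for some $f:X\to X'$ in $\fmod A$. Up to isomorphism, these are the functors defined by pp-pairs. They form an abelian category $\F$ on which evaluation at any module is exact. Subfunctors and subquotients are always taken in $\F$. The subfunctors of the forgetful functor $(A,-)$ are given by the pp-$1$-formulas. With $X''=\coker f$, we have an exact sequence $0\to(X'',-)\to(X',-)\to(X,-)\to\Phi\to0$, so
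\begin{equation}\label{dimformula}
\dim\Phi(M)=[X,M]-[X',M]+[X'',M].
\end{equation}
The functor $(X,-)_N$ is coherent: take $f$ to be a left $\add N$-approximation of $X$. For each indecomposable module $G$ there is a coherent functor whose dimension on $M$ is the multiplicity $\mu_G(M)$ of $G$ as a summand of $M$.

We use the following facts from \cite[Chapters 10 and 12]{Pre09}.
\begin{itemize}
\item[(F1)] If $\mathcal S\neq\F$ is a Serre subcategory, there is an indecomposable pure-injective module on which all functors in $\mathcal S$ vanish.
\item[(F2)] The category of additive functors on finite-dimensional left modules is locally coherent. There is a duality $\delta$ from $\F$ to its finitely presented objects such that $\Phi(G)\cong\Hom(\delta\Phi,G\otimes-)$. If $G$ is indecomposable pure-injective then $G\otimes-$ is indecomposable injective.
\end{itemize}

\subsection{Relative exactness and almost split sequences}
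Our reference here is \cite{ARS}. A minimal projective presentation $P_1\to P_0\to N\to0$ gives, for an arbitrary module $Z$, an exact sequence
\begin{equation}\label{fourterm}
0\to(N,Z)\to(P_0,Z)\to(P_1,Z)\to Z\otimes\Tr N\to0.
\end{equation}
A short exact sequence is \textbf{$N$-exact} if it stays exact under $(N,-)$. Put $L_N=A\oplus\Tr N$, a left module. The snake lemma applied to \eqref{fourterm} gives the following.

\begin{lemma}\label{Nexact}
A map $f$ of arbitrary modules is the first map of an $N$-exact sequence if and only if $f\otimes L_N$ is injective.
\end{lemma}

For an exact sequence $0\to K\to Q\to Y\to0$ and a module $w$, put
\[\alpha(w)=\dim\coker\bigl((Q,w)\to(K,w)\bigr),\quad\beta(w)=\dim\coker\bigl((w,Q)\to(w,Y)\bigr).\]
Then
\begin{equation}\label{defect}
\alpha(w)=[K,w]-[Q,w]+[Y,w]\quad\text{and}\quad\beta(w)=\alpha(\tau w),
\end{equation}
the second equality being Auslander's defect formula \cite[IV.4.1]{ARS}.

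For $u$ indecomposable, let $E_u\to u$ be the minimal right almost split map. If $u$ is projective then $E_u=\rad u$ and $\tau u=0$. In all cases
\begin{equation}\label{mult}
\mu_u(Z)=[Z,u]-[Z,E_u]+[Z,\tau u].
\end{equation}

The stable Auslander--Reiten quiver is obtained by deleting the $\tau$-orbits of the projectives and the injectives.

\begin{theorem}[\cite{HPR}]\label{HPRthm}
A component of the stable Auslander--Reiten quiver which contains a $\tau$-periodic module consists of $\tau$-periodic modules. It is either a quotient of $\Z T$ by an admissible group, with $T$ a simply laced Dynkin tree, or a tube $\Z A_\infty/\tau^p$.
\end{theorem}

\subsection{Tame algebras and endofinite modules}
The algebra $A$ is \textbf{tame} if the indecomposable modules of each dimension are, up to isomorphism, covered by finitely many one-parameter families. In that case $A^{\rm op}$ is tame too.

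\begin{lemma}\label{parameters}
Let $A$ be tame and let $(K_z)_{z\in\Xi}$ be an algebraic family of $\ell$-dimensional modules over an irreducible variety. There is a module $Z$ such that $\{z\mid K_z\cong Z\}$ has dimension at least $\dim\Xi-\ell$.
\end{lemma}
\begin{proof}
Taking direct sums, all $\ell$-dimensional modules are covered by finitely many families $(Z_y)$ with at most $\ell$ parameters. For one of these families, the constructible set $\{(z,y)\mid K_z\cong Z_y\}$ dominates $\Xi$. Some fibre over a point $y$ then has dimension at least $\dim\Xi-\ell$.
\end{proof}

An arbitrary module is \textbf{endofinite} if it has finite length over its endomorphism ring. Equivalently, its lattice of pp-definable subgroups has finite length. An indecomposable endofinite module of infinite dimension is \textbf{generic}. We need two theorems of Crawley-Boevey.

\begin{theorem}\label{CBthm}
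\begin{enumerate}
\item \cite[Section 5]{CB92} Let $\chi$ be an $\N$-valued function on finitely presented left modules which is additive on direct sums and satisfies $\chi(L'')\leq\chi(L)\leq\chi(L')+\chi(L'')$ whenever $L'\to L\to L''\to0$ is exact. Then $\chi$ is a finite sum of functions $L\mapsto\operatorname{length}_{\End G}(G\otimes L)$ with $G$ indecomposable and endofinite.
\item \cite[Theorem 5.4]{CB91} Let $A$ be tame and $G$ generic. There are a ring $R=k[t,1/f]$ and an $R$-$A$-bimodule $B$, free over $R$ of rank $\operatorname{length}_{\End G}G$, such that $G\cong k(t)\otimes_RB$. The fibres $B_\lambda=B/(t-\lambda)B$, for $f(\lambda)\neq0$, are indecomposable and pairwise non-isomorphic.
\end{enumerate}
\end{theorem}

In (2), the simple $\End G$-module is one-dimensional over $k(t)$. Also, a matrix over $R$ has the same rank as almost all of its specialisations. Hence, for each $\Phi\in\F$ and almost all $\lambda$,
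\begin{equation}\label{generic}
\operatorname{length}_{\End G}\Phi(G)=\dim_{k(t)}\Phi(G)=\dim\Phi(B_\lambda).
\end{equation}

\begin{lemma}\label{realise}
Let $A$ be tame and let $Z$ be an arbitrary module with a commuting action of a division $k$-algebra $\DD$, such that $\dim_\DD Z$ is finite. For any modules $X_1,\ldots,X_s$ there is a finite-dimensional module $Y$ with $[X_i,Y]=\dim_\DD(X_i,Z)$ for all $i$.
\end{lemma}
\begin{proof}
Apply Theorem \ref{CBthm}(1) to $\chi(L)=\dim_\DD(Z\otimes L)$. By \eqref{fourterm}, there are indecomposable endofinite modules $G_1,\ldots,G_l$ such that
\[\dim_\DD(X,Z)=\sum_j\operatorname{length}_{\End G_j}(X,G_j)\]
for all $X\in\fmod A$. If $G_j$ is finite-dimensional then this length is $[X,G_j]$. Replace each generic $G_j$ by a fibre satisfying \eqref{generic} for all the functors $(X_i,-)$, and take the direct sum.
\end{proof}

\section{Repeated subquotients of coherent functors}\label{repeated}

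This section does not use tameness. Its result is analogous to Rokhlin's lemma in ergodic theory. We begin with a form of an observation of Ziegler \cite[Section 4]{Zie84}.

\begin{lemma}\label{common}
Let $G$ be indecomposable pure-injective and let $\Phi_1,\Phi_2\in\F$ be nonzero on $G$. Then $\Phi_1$ and $\Phi_2$ have a common subquotient which is nonzero on $G$.
\end{lemma}
\begin{proof}
By (F2) there are nonzero maps $f_i:\delta\Phi_i\to G\otimes-$. Their images meet, because $G\otimes-$ is uniform. Choose a representable functor $P$ and a nonzero map $g:P\to G\otimes-$ with image in this intersection. As $P$ is projective, $g=f_ig_i$ for some $g_i:P\to\delta\Phi_i$. The kernels of the $g_i$ are finitely generated and lie in $\ker g$. So $P/(\ker g_1+\ker g_2)$ is finitely presented, is a subquotient of both $\delta\Phi_i$, and has a nonzero map to $G\otimes-$. Now apply $\delta^{-1}$.
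\end{proof}

We say that $\Theta$ \textbf{occurs $m$ times} in $\Phi$ if $\Phi$ has a finite filtration in which $m$ of the factors are isomorphic to $\Theta$. Every subquotient of $\Theta$ then also occurs $m$ times in $\Phi$.

Let $\rho:\F\to\R_{\geq0}$ be additive on short exact sequences. We call $\rho$ \textbf{diffuse} if, for every indecomposable endofinite $G$, there is $\Phi\in\F$ with $\rho(\Phi)=0$ and $\Phi(G)\neq0$.

\begin{proposition}\label{rokhlin}
If $\rho$ is diffuse and $\rho(V)>0$, then some $\Theta$ with $\rho(\Theta)>0$ occurs five times in $V$.
\end{proposition}
\begin{proof}
Choose $m$ with $m\rho(V)>4\rho((A,-))$. Let $\mathcal S$ consist of the functors having a finite filtration in which each factor is killed by $\rho$ or occurs $m$ times in $(A,-)$. This is a Serre subcategory.

Suppose $\mathcal S\neq\F$ and take $G$ as in (F1). Since $\rho$ is diffuse, $G$ is not endofinite. So $(A,-)$ has a filtration with $m$ factors which are nonzero on $G$. By repeated use of Lemma \ref{common}, these factors have a common subquotient which is nonzero on $G$. This subquotient lies in $\mathcal S$, a contradiction. Hence $V\in\mathcal S$.

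Take a filtration of $V$ witnessing this, and let $\Theta_1,\ldots,\Theta_r$ be its factors with $\rho(\Theta_j)>0$. For each $j$ choose a filtration of $(A,-)$ with $m$ factors isomorphic to $\Theta_j$. By repeated use of the Schreier refinement theorem, these $r$ filtrations have refinements which all have the same factors $\Phi_1,\ldots,\Phi_l$, up to order and isomorphism. Let $I_j$ index the factors which refine the $m$ copies of $\Theta_j$. Then
\[\sum_j\sum_{i\in I_j}\rho(\Phi_i)=m\rho(V)>4\sum_i\rho(\Phi_i).\]
So some $i$ with $\rho(\Phi_i)>0$ lies in five of the sets $I_j$. Then $\Phi_i$ is a subquotient of five of the $\Theta_j$, and so occurs five times in $V$.
\end{proof}

\section{Balanced sequences}\label{balanced}

In this section $A$ is tame and $N$ is a \textbf{generator-cogenerator}, that is, $A\oplus DA\in\add N$.

Consider exact sequences $0\to K\xrightarrow{\iota}Q\xrightarrow{\pi}Y\to0$ with $Q\in\add N$. We call $K$ an \textbf{$N$-syzygy} if there is such a sequence with $\beta(N)=0$. We call $Y$ an \textbf{$N$-cosyzygy} if there is one with $\alpha(N)=0$. A sequence is \textbf{balanced} if $\alpha(N)=\beta(N)=0$. In that case $\iota$ and $\pi$ are left and right $\add N$-approximations. The duality $D$ exchanges $N$-cosyzygies and $DN$-syzygies.

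By Lemma \ref{Nexact}, if an $N$-exact sequence has an $N$-syzygy as its middle term, then its first term is an $N$-syzygy. In particular, summands of $N$-syzygies are $N$-syzygies. By \eqref{defect}, $\alpha(N)=\beta(\tau^{-1}N)$. Applying this to a right approximation of $Y$, we see that
\begin{equation}\label{cosyz}
Y\text{ is an $N$-cosyzygy if and only if }(\tau^{-1}N,Y)_N=0.
\end{equation}

\begin{lemma}\label{bijection}
Balanced sequences give a bijection between the isomorphism classes of indecomposable $N$-syzygies $K\notin\add N$ and those of indecomposable $N$-cosyzygies $Y\notin\add N$. For corresponding $K$ and $Y$ we have $\dim Q\leq(\dim N)^2\min(\dim K,\dim Y)$.
\end{lemma}
\begin{proof}
Given $K$, let $\iota:K\to Q$ be its minimal left $\add N$-approximation and put $Y=\coker\iota$. Some map $f$ from $K$ to $\add N$ has $f\otimes L_N$ injective, and $f$ factors through $\iota$. So the sequence is balanced, by Lemma \ref{Nexact}. A nonzero summand of $Y$ in $\add N$ would split off from $Q$, contradicting minimality. Extending endomorphisms of $K$ to $Q$, and lifting endomorphisms of $Y$ to $Q$, give mutually inverse ring isomorphisms between $(K,K)_N$ and $(Y,Y)_N$. The first ring is local, so $Y$ is indecomposable.

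The dual construction starts from $Y$. In a balanced sequence whose end terms have no summand in $\add N$, both approximations are minimal. So the two constructions are inverse, and $Q$ is a summand of both $N^{[K,N]}$ and $N^{[N,Y]}$.
\end{proof}

\emph{For the rest of this section, suppose that there are infinitely many indecomposable $N$-syzygies.} Using Lemma \ref{bijection}, choose balanced sequences
\[0\to K_n\to Q_n\to Y_n\to0\qquad(n\geq1)\]
as follows.
\begin{itemize}
\item[(I)] Suppose infinitely many indecomposable $N$-syzygies have the same dimension. Take the direct sum of the sequences belonging to $n$ of them. Each of $K_n$ and $Y_n$ is then a sum of $n$ pairwise non-isomorphic indecomposables, whose dimensions are bounded independently of $n$.
\item[(II)] Otherwise, each dimension contains only finitely many indecomposable $N$-syzygies and $N$-cosyzygies. Take the $K_n$ indecomposable and pairwise non-isomorphic. The same then holds for the $Y_n$.
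\end{itemize}
In both cases $d_n=\dim Q_n$ tends to infinity. Limits will be taken along a fixed non-principal ultrafilter. Let $\alpha_n,\beta_n$ be the defects of the $n$th sequence and put
\[\al(w)=\lim\alpha_n(w)/d_n,\qquad\be(w)=\lim\beta_n(w)/d_n.\]
These are finite, non-negative and additive on direct sums.

\begin{proposition}\label{key}
For an indecomposable module $v$, we have $\al(v)=0$ if and only if $\al(\tau v)=0$.
\end{proposition}
\begin{proof}
By \eqref{defect}, $\al(\tau v)=\be(v)$. Dualising preserves cases (I) and (II) and exchanges $\al$ with $\be$. So it suffices to derive a contradiction from $\al(v)=0$ and $\be(v)>0$. We will construct a family of modules with too many parameters.

\smallskip
\textbf{Step 1: choosing subquotients.}
Put $\rho(\Phi)=\lim\dim\Phi(Y_n)/d_n$ for $\Phi\in\F$. This is finite and additive. The functor $(v,-)_N$ has dimension $\beta_n(v)$ on $Y_n$, and the local ring $\End v$ acts on it. Let $V$ be the subfunctor annihilated by $\rad\End v$. Then $V(Y_n)$ is the socle of $(v,Y_n)_N$ over $\End v$, so $\beta_n(v)\leq[v,v]\dim V(Y_n)$. Thus $\rho(V)>0$.

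We claim that $V(Y_n)$ has a filtration by $\End Y_n$-submodules, with $m$ distinguished factors $V_1,\ldots,V_m$ of a common dimension $\theta_n$, such that $\lim\theta_n/d_n>0$ and $\Aut Y_n$ acts on $\bigoplus_jV_j$ through an algebraic group of dimension at most $e_n$, where
\begin{equation}\label{gain}
m\lfloor\theta_n^2/4\rfloor-e_n\geq\theta_n^2/4-d_n-2.
\end{equation}

In case (I), the Harada--Sai lemma bounds the nilpotency index of $\rad\End Y_n$ independently of $n$. Take $m=1$ and let $V_1$ be a largest radical layer of $V(Y_n)$. The group $\Aut Y_n$ acts on it through $(k^\times)^n$, so we may take $e_n=n\leq d_n$.

In case (II), $\rho$ is diffuse. Indeed, if $G$ is finite-dimensional, the functor with dimension $\mu_G$ is killed by $\rho$. Now let $G$ be generic. The functor $\Phi=(\tau^{-1}N,-)_N$ vanishes on every $Y_n$ by \eqref{cosyz}. If $\Phi(G)=0$, then \eqref{generic} and \eqref{cosyz} give infinitely many indecomposable $N$-cosyzygies of one dimension, which is excluded. So Proposition \ref{rokhlin} applies, and some $\Theta$ with $\rho(\Theta)>0$ occurs five times in $V$. Take $m=5$ and $V_j\cong\Theta(Y_n)$. These isomorphisms are natural, so $\Aut Y_n$ acts through $\mathrm{GL}(\Theta(Y_n))$ and we may take $e_n=\theta_n^2$. This proves the claim.

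\smallskip
\textbf{Step 2: a family of modules.}
Fix $n$ and drop it from the notation. Put $b=\lfloor\theta/2\rfloor$ and $a=mb$. For each $j$ choose maps $x_{j1},\ldots,x_{jb},y_{j1},\ldots,y_{j,\theta-b}$ from $v$ to $Y$ whose classes lie in $V(Y)$ and represent a basis of $V_j$. Let $\Xi$ be the affine space of $m$-tuples $z=(z_j)$ of $b\times(\theta-b)$ matrices, so that $\dim\Xi=m\lfloor\theta^2/4\rfloor$. Let $\xi_z:v^a\to Y$ have components
\[x_{jp}+\sum_q(z_j)_{pq}\,y_{jq}.\]
Their classes span an $a$-dimensional subspace $W_z$ of $V(Y)$. The subspace which $W_z$ induces in the factor $V_j$ is the graph of $z_j$. Hence, for each $z$,
\begin{equation}\label{orbit}
\dim\{z'\in\Xi\mid W_{z'}=\sigma W_z\text{ for some }\sigma\in\Aut Y\}\leq e.
\end{equation}

Define $K_z$ by the exact sequence
\[0\to K_z\xrightarrow{\ \iota_z\ }Q\oplus v^a\xrightarrow{(\pi,\xi_z)}Y\to0.\]
A linear section of $\pi$ identifies each $K_z$ with the vector space $K\oplus v^a$ and shows that this is an algebraic family. Its dimension $\ell$ is at most $(1+(\dim v)^2)d$, since $a\leq[v,Y]$.

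For any module $w$, the cokernel of $(\iota_z,w)$ is the kernel of $\Ext^1(Y,w)\to\Ext^1(Q\oplus v^a,w)$. This lies in the kernel of $\Ext^1(Y,w)\to\Ext^1(Q,w)$, which has dimension $\alpha(w)$. So $(\iota_z,N)$ is onto, and the image of $(\iota_z,v)$ has codimension at most $\alpha(v)$.

\smallskip
\textbf{Step 3: isomorphism classes in the family.}
Fix a module $Z$ of dimension $\ell$. Let $\mathcal P$ be the constructible set of pairs $(z,U)$ such that, for some isomorphism $\phi:Z\to K_z$, the subspace $U\subseteq(Z,v)$ is the image of $(\iota_z\phi,v)$. Such $U$ have codimension at most $\alpha(v)$, so they lie in a union of Grassmannians of dimension at most $\alpha(v)\,\ell\dim v$.

Suppose $(z,U)$ and $(z',U)$ lie in $\mathcal P$, with isomorphisms $\phi$ and $\phi'$. Every component of $\iota_{z'}\phi':Z\to Q\oplus v^a$ factors through $\iota_z\phi$, and conversely. Two maps with the same source and target which factor through each other differ by an automorphism of the target. (Compare their left minimal versions \cite[I.2]{ARS} and use Krull--Schmidt.) So $\iota_{z'}\phi'=\gamma\iota_z\phi$ with $\gamma\in\Aut(Q\oplus v^a)$. Passing to cokernels gives $\sigma\in\Aut Y$ with
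\[\sigma\circ(\pi,\xi_z)=(\pi,\xi_{z'})\circ\gamma.\]
Restrict this to $v^a$ and work modulo maps through $\add N$. Since $\End v$ acts on $V(Y)$ by scalars, we obtain $\sigma W_z\subseteq W_{z'}$. The dimensions agree, so $\sigma W_z=W_{z'}$.

By \eqref{orbit}, the fibres of $(z,U)\mapsto U$ therefore have dimension at most $e$. Hence
\[\dim\{z\mid K_z\cong Z\}\leq\dim\mathcal P\leq e+\alpha(v)\,\ell\dim v.\]

Combining this with Lemma \ref{parameters} and \eqref{gain} gives
\[\theta_n^2/4-d_n-2\leq\bigl(1+(\dim v)^2\bigr)\,d_n\,\bigl(1+\alpha_n(v)\dim v\bigr).\]
Divide by $d_n^2$ and take the limit. The left side has a positive limit and the right side has limit $0$. This is the required contradiction.
\end{proof}

\section{Relative syzygies over tame algebras}\label{syzygies}

Proposition \ref{key} will show that the middle terms of large balanced sequences consist almost entirely of modules whose whole $\tau$-orbit lies in $\add N$. The next lemma lets us enlarge $N$ without creating new orbits of that kind. Its argument is of the type used by Auslander and Smal\o{} to find Ext-injectives in subcategories \cite{AS81}.

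For a module $M$, let $v_M$ be the kernel of a minimal right $\add M$-approximation of $DA$.

\begin{lemma}\label{nonhom}
No indecomposable summand $G$ of $v_M$ satisfies $G\cong\tau G$.
\end{lemma}
\begin{proof}
Let $\pi:M'\to DA$ be the approximation and $j:G\to M'$ the inclusion of such a summand. Let $0\to G\xrightarrow{i}E\xrightarrow{p}G\to0$ be the almost split sequence. By minimality of $\pi$, the map $j$ is not split. So $j=ei$ for some $e:E\to M'$. As $\pi ei=0$, we have $\pi e=cp$ for some $c:G\to DA$. Since $DA$ is injective, $c$ extends along $j$. Since $\pi$ is an approximation, it follows that $c=\pi bj$ for some $b\in\End M'$.

Now $e'=e-bjp$ satisfies $\pi e'=0$ and $e'i=j$. Thus $e'$ maps $E$ into $v_M$, and composing it with the projection to $G$ splits $i$. This is impossible.
\end{proof}

\begin{theorem}\label{finitesyz}
Let $A$ be tame and let $X$ be a module. There is a generator-cogenerator $N$ with $X\in\add N$ which has only finitely many indecomposable $N$-syzygies.
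\end{theorem}
\begin{proof}
Put $N^\circ=A\oplus DA\oplus\rad A\oplus X$. Let $H$ be the finite set of $\tau$-periodic indecomposables whose whole $\tau$-orbit lies in $\add N^\circ$, and put $h=\sum_{u\in H}\dim u$. Let $\mathcal M$ be the set of indecomposables at distance at most $h^2+1$ from $H$ in the Auslander--Reiten quiver. It is finite, as the quiver is locally finite.

Consider the $\tau$-orbits which contain a summand of some $v_M$, with $M\in\mathcal M$, but no summand of $N^\circ$. Obtain $N$ by adding to $N^\circ$ one module from each of these orbits. By Lemma \ref{nonhom}, no added module is fixed by $\tau$. So the periodic orbits contained in $\add N$ are still exactly those in $H$.

Suppose that there are infinitely many indecomposable $N$-syzygies, and use the notation of Section \ref{balanced}. The function $\al$ vanishes on $\add N$. By Proposition \ref{key},
\begin{equation}\label{orbits}
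\al\text{ vanishes on every $\tau$-orbit which meets }\add N.
\end{equation}
In particular $\al(v_M)=0$ for $M\in\mathcal M$.

For $u$ indecomposable, put $t(u)=\lim\mu_u(Q_n)/d_n$. Then $t$ is supported on $\add N$ and $\sum_ut(u)\dim u=1$. Since $\mu_u(K_n)$ and $\mu_u(Y_n)$ are at most $1$, equations \eqref{defect} and \eqref{mult} give
\begin{equation}\label{mesh}
\al(E_u)=\al(u)+\al(\tau u)+t(u).
\end{equation}

\smallskip
\textbf{Step 1: $t$ is supported on $H$.}
Let $u\in\add N$ be indecomposable and not in $H$. For some $j\geq0$, the module $w=\tau^ju$ is nonzero and is either projective or outside $\add N$. In both cases $\al(E_w)=0$. In the first case this is because $E_w\in\add\rad A$. In the second it follows from \eqref{orbits} and \eqref{mesh}, since $t(w)=0$.

If $u'$ is non-projective and $\al(E_{\tau u'})=0$, then $\al(E_{u'})=0$. Indeed, an indecomposable summand $v$ of $E_{u'}$ is either projective or has $\tau v$ a summand of $E_{\tau u'}$, and \eqref{orbits} or Proposition \ref{key} applies. Using this $j$ times gives $\al(E_u)=0$. So $t(u)=0$ by \eqref{mesh}.

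It follows that $H$ is non-empty and that $t(u_0)\geq1/h$ for some $u_0\in H$.

\smallskip
\textbf{Step 2: $\al(M)\leq1$ for $M\in\mathcal M$.}
There is an exact sequence $0\to v_M\to M^a\to DA$, with $a\geq1$ because $(M,DA)\neq0$. So for every module $Z$,
\[0\leq[Z,M^a]-[Z,v_M]\leq[Z,DA]=\dim Z.\]
By \eqref{defect}, $\alpha_n(M^a)\leq\alpha_n(v_M)+\dim K_n+\dim Y_n=\alpha_n(v_M)+d_n$. Now take the limit.

\smallskip
\textbf{Step 3: the stable component of $u_0$.}
By Theorem \ref{HPRthm}, this component is a quotient of $\Z T$, where $T$ is Dynkin or $A_\infty$. For a vertex $x$ of $T$, let $f(x)$ and $\bar t(x)$ be the averages of $\al$ and $t$ over the corresponding finite $\tau$-orbit. By \eqref{orbits}, $\al$ vanishes on all non-stable modules. So averaging \eqref{mesh} gives
\[\sum_{y\sim x}f(y)=2f(x)+\bar t(x),\]
where the sum is over the neighbours of $x$ in $T$. The orbit of $u_0$ has at most $h$ elements, so $\bar t(x_0)\geq1/h^2$ for a vertex $x_0$ corresponding to it.

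If $T$ is Dynkin, multiply by $f(x)\geq0$ and sum over $x$. The positive definite quadratic form of $T$ is then non-positive on $f$. So $f=0$ and hence $\bar t=0$, a contradiction.

If $T=A_\infty$, number its vertices $1,2,\ldots$ and put $f(0)=0$. Then
\[f(x+1)-f(x)=f(x)-f(x-1)+\bar t(x).\]
These differences are therefore non-negative, and are at least $1/h^2$ for $x\geq x_0$. So $f(x_0+h^2+1)>1$. All modules in the orbit at level $x_0+h^2+1$ belong to $\mathcal M$. This contradicts Step 2.
\end{proof}

\begin{cor}\label{resolution}
Let $A$ be tame and let $X$ be a module. There is a generator-cogenerator $N$ with $X\in\add N$ such that every module $Y$ has an $N$-exact sequence
\begin{equation}\label{res}
0\to Q'\to Q\to Y\to0\qquad\text{with }Q',Q\in\add N.
\end{equation}
\end{cor}
\begin{proof}
Take $N'$ as in Theorem \ref{finitesyz} and let $N$ be the sum of all indecomposable $N'$-syzygies. These include the summands of $N'$. A right $\add N$-approximation $Q\to Y$ gives an $N'$-exact sequence whose middle term is an $N'$-syzygy. So its kernel is an $N'$-syzygy, and lies in $\add N$.
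\end{proof}

By a lemma of Auslander (see \cite[Lemma 2.1]{EHIS}), a generator-cogenerator $N$ admits the sequences \eqref{res} if and only if $\End N$ has global dimension at most three. The case $X=0$ is thus the theorem of \cite{CCWX} mentioned in the introduction.

\section{Dimensions of pp-pairs and Presburger arithmetic}\label{presburger}

Let $A$ be tame and let $N$ be a generator-cogenerator admitting the sequences \eqref{res}. We may assume $N=N_1\oplus\cdots\oplus N_s$ with the $N_i$ indecomposable and pairwise non-isomorphic. Write $[Q]\in\Z^s$ for the vector of multiplicities of $Q\in\add N$. Put
\[\mathbf h(Y)=([N_1,Y],\ldots,[N_s,Y]),\]
and let $c:\Z^s\to\Z^s$ be the linear map with $c([N_i])=\mathbf h(N_i)$.

Let $\Gamma=\End N$ and $L=L_N$. Then $N\otimes_AL$ is a finite-dimensional left $\Gamma$-module. For a submodule $U$ of it, define the coherent functor
\[\Omega_U=(N,-)\otimes_\Gamma U.\]
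For $Q\in\add N$, the $\Gamma$-module $(N,Q)$ is projective, so $\Omega_U(Q)$ is naturally a subspace of $Q\otimes L$. Put $\udim U=(\dim\Omega_U(N_i))_i$, the dimension vector of $U$. Only finitely many such vectors occur, so
\[C=\{g\in\R^s\mid g\cdot\udim U\geq0\text{ for all submodules }U\subseteq N\otimes L\}\]
is a rational polyhedral cone.

We use the following result on linear matrices, due to Cohn and to Fortin and Reutenauer \cite[Theorem 1]{FR04}. Let $T_1,\ldots,T_l:W_1\to W_2$ be linear maps of finite-dimensional spaces such that $\dim\sum_jT_jW\geq\dim W$ for every subspace $W\subseteq W_1$. Let $\DD$ be the free skew field over $k$ on $x_1,\ldots,x_l$. Then $\sum_jT_j\otimes x_j:W_1\otimes\DD\to W_2\otimes\DD$ is injective. Here the $x_j$ act by left multiplication.

\begin{proposition}\label{cone}
We have $\{\mathbf h(Y)\mid Y\in\fmod A\}=c(C\cap\Z^s)$. Moreover, if $g=[Q]-[Q']$ for a sequence \eqref{res}, then $\mathbf h(Y)=c(g)$ and $\dim\Omega_U(Y)=g\cdot\udim U$.
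\end{proposition}
\begin{proof}
Applying $(N,-)$ to \eqref{res} gives $\mathbf h(Y)=c(g)$. Tensoring the result with $U$ gives an exact sequence
\[\Omega_U(Q')\to\Omega_U(Q)\to\Omega_U(Y)\to0.\]
Its first map is a restriction of $Q'\otimes L\to Q\otimes L$, which is injective by Lemma \ref{Nexact}. So $g\cdot\udim U=\dim\Omega_U(Y)\geq0$ and $g\in C$.

Conversely, let $g\in C\cap\Z^s$ and write $g=[Q]-[Q']$ with $Q,Q'\in\add N$. Let $f_1,\ldots,f_l$ be a basis of $(Q',Q)$. Given a subspace $W\subseteq Q'\otimes L$, let $U\subseteq N\otimes L$ be the sum of its images under all maps $p\otimes L$ with $p:Q'\to N$. This is a $\Gamma$-submodule. Since the identity of $Q'$ factors through a power of $N$, we have $W\subseteq\Omega_U(Q')$ and $\Omega_U(Q)=\sum_j(f_j\otimes L)W$. As $g\cdot\udim U\geq0$,
\[\dim\sum_j(f_j\otimes L)W=\dim\Omega_U(Q)\geq\dim\Omega_U(Q')\geq\dim W.\]

Consider $f=\sum_jf_j\otimes x_j:Q'\otimes_k\DD\to Q\otimes_k\DD$. It commutes with $A$ and with right multiplication by $\DD$. By the result just quoted, $f\otimes_AL$ is injective. By Lemma \ref{Nexact}, $f$ is the first map of an $N$-exact sequence. Its cokernel $Z$ is finite-dimensional over $\DD$, and
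\[\dim_\DD(N_i,Z)=[N_i,Q]-[N_i,Q'].\]
Lemma \ref{realise} now gives a finite-dimensional module $Y$ with $\mathbf h(Y)=c(g)$.
\end{proof}

\begin{theorem}\label{main}
Let $A$ be tame and let $\Phi_1,\ldots,\Phi_r$ be coherent functors. Then
\[\{(\dim\Phi_1(M),\ldots,\dim\Phi_r(M))\mid M\in\fmod A\}\]
is a finitely generated submonoid of $\N^r$. If $k$ is recursive, generators can be computed from structure constants for $A$ and pp-pairs defining the $\Phi_j$.
\end{theorem}
\begin{proof}
Let $X$ be the sum of the modules which appear in the formulas \eqref{dimformula} for the $\Phi_j$, and take $N$ as in Corollary \ref{resolution}. Each $\dim\Phi_j(M)$ is then an integral linear function of $\mathbf h(M)$. By Proposition \ref{cone}, the set in question is the image of $C\cap\Z^s$ under a linear map. The monoid $C\cap\Z^s$ is finitely generated by Gordan's lemma.

Now let $k$ be recursive. We can effectively list modules, compute Hom-spaces, decompose modules and find free realisations of pp-formulas \cite[Section 3]{Gre21}. If $(X_\varphi,\bar x)$ freely realises $\varphi$, then
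\[\dim\varphi(M)=[X_\varphi,M]-[X_\varphi/\bar xA,M].\]
So we can compute a suitable $X$.

Search for a module $N'$ such that $\End(A\oplus DA\oplus X\oplus N')$ has global dimension at most three. Each candidate is tested by computing the first terms of minimal projective resolutions of the simple modules. The search terminates by Corollary \ref{resolution}. From its output we compute $N$, $c$, $L$ and the linear functions above.

Whether $N\otimes L$ has a submodule of a given dimension vector is a first-order statement about $k$, and is decided by quantifier elimination. So we can compute inequalities defining $C$. From these one computes generators of $C\cap\Z^s$, and then their images.
\end{proof}

\begin{cor}\label{positiv}
Let $A$ be tame and let $a_1,\ldots,a_r\in\Z$. Then $\sum_ja_j\dim\Phi_j(M)\geq0$ for all $M\in\fmod A$ if and only if there are $m\geq1$ and $\Omega\in\F$ such that
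\[m\sum_ja_j\dim\Phi_j(M)=\dim\Omega(M)\quad\text{for all }M\in\fmod A.\]
\end{cor}
\begin{proof}
Suppose the inequality holds, and keep the notation of the last proof. There is an integral linear form $\lambda$ such that the sum equals $\lambda(g)$ whenever $\mathbf h(M)=c(g)$. By Proposition \ref{cone}, $\lambda$ is non-negative on $C\cap\Z^s$, and hence on $C$. By Farkas' lemma, a positive multiple of $\lambda$ is a finite sum of forms $g\mapsto g\cdot\udim U$. Let $\Omega$ be the direct sum of the corresponding functors $\Omega_U$, and use the last assertion of Proposition \ref{cone}. The converse is clear.
\end{proof}

\section{Decidability for theories of finite-dimensional modules}\label{decidability}

Since $k$ is infinite, the Baur--Monk theorem \cite{Pre88} says that each sentence in the language of $A$-modules is equivalent to a boolean combination of conditions $\Phi(M)=0$ with $\Phi\in\F$. If $k$ is recursive, such a combination can be found by searching through formal proofs \cite[Section 2]{Gre21}.

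\begin{theorem}\label{decidable}
Let $A$ be a tame algebra over a recursive algebraically closed field. There is an algorithm which, given pp-pairs $\Phi_1,\ldots,\Phi_r$ and a formula $\Delta(y_1,\ldots,y_r)$ of Presburger arithmetic, decides whether
\[\Delta(\dim\Phi_1(M),\ldots,\dim\Phi_r(M))\]
holds for all $M\in\fmod A$. In particular, the theory of finite-dimensional $A$-modules is decidable.
\end{theorem}
\begin{proof}
Use Theorem \ref{main} to compute generators $b_1,\ldots,b_l\in\N^r$. The question becomes whether $\Delta(n_1b_1+\cdots+n_lb_l)$ holds for all $n_1,\ldots,n_l\in\N$. This is a sentence of Presburger arithmetic, which is decidable. By Baur--Monk, first-order sentences are a special case.
\end{proof}

\subsection{Axioms}
For an arbitrary module $M$, let $\F_M$ be the quotient of $\F$ by the Serre subcategory of functors vanishing on $M$. Its objects are the pp-sorts and its morphisms are the maps between them which are pp-definable in $M$. Exactness in $\F_M$ is tested by evaluating at $M$ \cite[Section 12.3]{Pre09}.

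We say that $M$ satisfies the \textbf{pigeonhole principle} if $\Theta(M)=0$ whenever there are exact sequences
\begin{equation}\label{pigeon}
0\to\Phi'\to\Phi\to\Phi''\to0,\qquad0\to\Phi'\to\Phi\oplus\Theta\to\Phi''\to0
\end{equation}
in $\F_M$. Each choice of pp-formulas for the sorts and maps gives a first-order sentence. So the principle is an axiom scheme, and counting dimensions shows that it holds in finite-dimensional modules. The next theorem resembles Tarski's theorem on paradoxical decompositions.

\begin{theorem}\label{axioms}
Let $A$ be tame. An arbitrary module is a model of the theory of finite-dimensional modules if and only if it satisfies the pigeonhole principle.
\end{theorem}
\begin{proof}
Let $M$ satisfy the principle. We must show that each sentence true in $M$ has a finite-dimensional model. Both modules and functors are closed under finite direct sums. So, by Baur--Monk, it suffices to show the following: if $\Psi(M)=0$ and $\Psi'(M)\neq0$, then some $Y\in\fmod A$ has $\Psi(Y)=0$ and $\Psi'(Y)\neq0$.

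Suppose there is no such $Y$. Looking at the finitely many generators given by Theorem \ref{main}, we find $n$ with $\dim\Psi'\leq n\dim\Psi$ on $\fmod A$. By Corollary \ref{positiv}, there are $m\geq1$ and $\Omega\in\F$ such that $\Theta=(\Psi')^m\oplus\Omega$ has the same dimension as $\Psi^{mn}$ on every module in $\fmod A$.

The Grothendieck group $K_0(\F)$ is generated by the functors $(X,-)$ with $X$ indecomposable. Their dimension functions are linearly independent by \eqref{mult}. So $\Theta$ and $\Psi^{mn}$ have the same class in $K_0(\F)$, and therefore $\Theta$ has class $0$ in $K_0(\F_M)$.

By Heller's criterion \cite[Exercise II.6.4]{Wei13}, an object $\Theta$ of an abelian category has class $0$ exactly when sequences of the form \eqref{pigeon} exist. Hence $\Theta(M)=0$, contradicting $\Psi'(M)\neq0$.
\end{proof}

\subsection{Wild algebras}
Let $\Lambda_n$ be the path algebra of the quiver with two vertices and $n+1$ parallel arrows. If $A$ is finitely controlled wild (see \cite[Section 4]{GP16}), then for each $n$ there are a faithful exact $k$-linear functor $F:\fmod\Lambda_n\to\fmod A$ and a module $B$ such that $F$ induces isomorphisms $(U,U')\cong(FU,FU')_B$.

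\begin{proposition}\label{wild}
Let $A$ be finitely controlled wild. Then the monoid in Theorem \ref{main} fails to be finitely generated for some list of coherent functors. If $k$ is recursive, the theory of finite-dimensional $A$-modules is undecidable.
\end{proposition}
\begin{proof}
As in \cite{GP16}, $I=(F\Lambda_n,-)_B$ is an interpretation functor from $\fmod A$ to $\fmod\Lambda_n$ with $IF\cong\mathrm{id}$. Composing with $I$ effectively turns pp-pairs over $\Lambda_n$ into pp-pairs over $A$ with the same set of dimension tuples. So it is enough to treat $\Lambda_n$ for suitable $n$.

The $\Lambda_n$-modules whose arrows are all invertible are those on which a certain $\Psi\in\F$ vanishes. They correspond to $n$-tuples of invertible matrices. For each group word $w$ we can write down a pp-pair whose dimension on these modules is $\rank(w-1)$. By Mal'cev's theorem, an element of a finitely generated group is trivial in all finite quotients if and only if it is trivial in all finite-dimensional representations over $k$.

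The group $\langle a,b\mid r\rangle$ with $r=ab^2a^{-1}b^{-3}$ is sofic but not residually finite \cite{Pes08}. Choose a word $w$ which is non-trivial in this group but trivial in all its finite quotients. For pairs of invertible matrices, $\rank(r-1)=0$ then implies $\rank(w-1)=0$. If the monoid for $\Psi$ and these two ranks were finitely generated, there would be a constant $\kappa$ with $\rank(w-1)\leq\kappa\rank(r-1)$ for all such pairs. But sofic approximations give $d\times d$ permutation matrices with $\rank(r-1)=o(d)$ and $\rank(w-1)\geq d/2-o(d)$.

Finally, there is a finitely presented group for which it is undecidable whether a word $w$ is trivial in all finite quotients (\cite{Slo81}, see also \cite[Section 2]{BW15}). For each $w$, this asks whether a sentence computable from $w$ holds in all finite-dimensional $\Lambda_n$-modules, where $n$ is the number of generators.
\end{proof}

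\begin{thebibliography}{CCWX26}

\bibitem[ARS95]{ARS} M.~Auslander, I.~Reiten and S.~O. Smal\o. \emph{Representation theory of Artin algebras}. Cambridge University Press, 1995.

\bibitem[AS81]{AS81} M.~Auslander and S.~O. Smal\o. Almost split sequences in subcategories. \emph{J. Algebra} 69:426--454, 1981.

\bibitem[Bau75]{Bau75} W.~Baur. Decidability and undecidability of theories of abelian groups with predicates for subgroups. \emph{Compositio Math.} 31:23--30, 1975.

\bibitem[Bau80]{Bau80} W.~Baur. On the elementary theory of quadruples of vector spaces. \emph{Ann. Math. Logic} 19:243--262, 1980.

\bibitem[BW15]{BW15} M.~R. Bridson and H.~Wilton. The triviality problem for profinite completions. \emph{Invent. Math.} 202:839--874, 2015.

\bibitem[CCWX26]{CCWX} L.~Chen, Z.~Chen, Y.~Wen and W.~Xia. Auslander--Reiten translation and the representation dimension of tame algebras. arXiv:2611.41684, 2026.

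\bibitem[CB91]{CB91} W.~Crawley-Boevey. Tame algebras and generic modules. \emph{Proc. London Math. Soc. (3)} 63:241--265, 1991.

\bibitem[CB92]{CB92} W.~Crawley-Boevey. Modules of finite length over their endomorphism rings. In \emph{Representations of algebras and related topics}, London Math. Soc. Lecture Note Ser. 168, pages 127--184, 1992.

\bibitem[EHIS04]{EHIS} K.~Erdmann, T.~Holm, O.~Iyama and J.~Schr\"oer. Radical embeddings and representation dimension. \emph{Adv. Math.} 185:159--177, 2004.

\bibitem[Fei23]{Fei23} J.~Fei. Tropical $F$-polynomials \& general presentations. \emph{J. London Math. Soc. (2)} 107:2079--2120, 2023.

\bibitem[FR04]{FR04} M.~Fortin and C.~Reutenauer. Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank. \emph{S\'em. Lothar. Combin.} 52:B52f, 2004.

\bibitem[Gei94]{Gei94} G.~Geisler. \emph{Zur Modelltheorie von Moduln}. PhD thesis, Universit\"at Freiburg, 1994.

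\bibitem[Gre21]{Gre21} L.~Gregory. Decidability of theories of modules over tubular algebras. \emph{Proc. London Math. Soc. (3)} 123:460--497, 2021.

\bibitem[GP16]{GP16} L.~Gregory and M.~Prest. Representation embeddings, interpretation functors and controlled wild algebras. \emph{J. London Math. Soc. (2)} 94:747--766, 2016.

\bibitem[HPR80]{HPR} D.~Happel, U.~Preiser and C.~M. Ringel. Vinberg's characterization of Dynkin diagrams using subadditive functions with application to $D\mathrm{Tr}$-periodic modules. In \emph{Representation theory II}, Lecture Notes in Math. 832, pages 280--294, 1980.

\bibitem[Iya03]{Iya03} O.~Iyama. Finiteness of representation dimension. \emph{Proc. Amer. Math. Soc.} 131:1011--1014, 2003.

\bibitem[Pes08]{Pes08} V.~G. Pestov. Hyperlinear and sofic groups: a brief guide. \emph{Bull. Symbolic Logic} 14:449--480, 2008.

\bibitem[Pre88]{Pre88} M.~Prest. \emph{Model theory and modules}. Cambridge University Press, 1988.

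\bibitem[Pre09]{Pre09} M.~Prest. \emph{Purity, spectra and localisation}. Cambridge University Press, 2009.

\bibitem[Slo81]{Slo81} A.~M. Slobodsko\u{\i}. Undecidability of the universal theory of finite groups. \emph{Algebra i Logika} 20:207--230, 1981.

\bibitem[Wei13]{Wei13} C.~A. Weibel. \emph{The $K$-book}. American Mathematical Society, 2013.

\bibitem[Zie84]{Zie84} M.~Ziegler. Model theory of modules. \emph{Ann. Pure Appl. Logic} 26:149--213, 1984.

\end{thebibliography}
\end{document}
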